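\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Learning the Sherrington--Kirkpatrick Model\\ at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the problem of learning the Sherrington--Kirkpatrick model, the Ising model on $p$ spins with independent Gaussian couplings, from independent samples at inverse temperature $\beta$. Polynomial-time learning was known only for $\beta=O(\sqrt{\log p})$. We show that, for any fixed accuracy and confidence, the model can be properly learned in total variation in polynomial time, uniformly over \emph{all} $\beta$. We also determine when the couplings themselves can be found. For $\beta\ge1$, approximate recovery from polynomially many samples is possible if and only if $\beta=O(\log p)$, and exact recovery with probability $1-1/p$ is possible if and only if $\beta=O(\sqrt{\log p})$. Both thresholds are attained in polynomial time.

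The proofs build on an idea of Scarlett and Cevher: a group of highly correlated nodes hides its internal edges even from approximate recovery. We show that a cold spin glass forms such a group by itself. This gives the lower bounds, and it also gives the algorithm, which replaces the group by a strong clique. The main step is a quadratic bound on the fraction of spins with a small local field, valid at every system size and temperature.
\end{abstract}

\section{Introduction}

Learning an Ising model from samples is a basic task in statistics, machine learning and statistical physics. The general-purpose algorithms for it have a cost that is exponential in the \emph{width}, the largest total coupling strength at a node. The Sherrington--Kirkpatrick (SK) model \cite{SK75} has width of order $\beta\sqrt p$, and it has become the standard test of whether learning is possible beyond bounded width.

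A sequence of works \cite{Ana24,GM24,CK25} has extended the range of efficient learning from small constant $\beta$, to the high-temperature phase $\beta<1$, and then to $\beta=O(\sqrt{\log p})$. To our knowledge, neither a polynomial-time algorithm nor a superpolynomial lower bound was known at lower temperatures. The obstacle is that some spins then feel a field so strong that they are never seen to flip on their own.

Scarlett and Cevher \cite{SC16} used this effect to prove lower bounds. They designed ferromagnets in which large groups of nodes almost always agree, and showed by a counting argument that the edges inside the groups cannot be recovered even approximately. We carry this idea to a model that cannot be designed. We prove that such a group arises in a typical SK instance, and we describe it accurately enough to learn everything outside it.

\subsection{Problem Statement}

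Let $p\ge3$ and $\beta>0$. Let $J$ be a symmetric matrix with zero diagonal and independent entries $J_{ij}\sim N(0,1/p)$ for $i<j$. The SK model is the distribution on $\{-1,1\}^p$ given by
\begin{equation}
P_J(x)\propto e^{\beta H(x)},\qquad H(x)=\sum_{i<j}J_{ij}x_ix_j .
\end{equation}
The learner knows $p$ and $\beta$ and receives $n\ge1$ independent samples from $P_J$. Probabilities are over both $J$ and the samples, and $\beta$ may depend on $p$ in any way.

\textbf{Distribution Learning:} The learner must output the couplings of an Ising model $\widetilde P$ with $d_{\rm TV}(\widetilde P,P_J)\le\epsilon$.

\textbf{Recovery of the Couplings:} The learner outputs signs $\hat s_{ij}\in\{-1,1\}$, and $\err$ denotes the fraction of pairs with $\hat s_{ij}\ne\sgn J_{ij}$. We write $n^*(\delta)$ for the least $n$ at which some learner has $\EE[\err]\le\delta$. \emph{Approximate recovery} refers to a fixed $\delta\in(0,\frac12)$, and \emph{exact recovery} to the event $\err=0$.

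\textbf{Notation and Terminology:} The \emph{field} of spin $i$ in configuration $x$ is $h_i(x)=x_i(Jx)_i$. We write $x^A$ for $x$ with the spins in $A$ reversed, and $y^\pm=\max\{\pm y,0\}$. Logarithms are natural. The letters $c,C$ denote positive absolute constants that may change between occurrences, while subscripted constants stay fixed. Time is counted in arithmetic operations.

\subsection{Related Work}

Efficient algorithms for bounded degree or bounded width were given in \cite{Bre15,VMLC16,KM17,WSD19}. Exponential lower bounds for exact graph recovery appear in \cite{SW12,Sha14}, and for approximate recovery in \cite{SC16}. These lower bounds use ferromagnets. Any Ising model can be learned in total variation from $O(p^2/\epsilon^2)$ samples if computation is ignored \cite{DMR20}. Efficient estimators under functional inequalities or bounded width are studied in \cite{DKY25}, and computational limits on learning to sample in \cite{RV26}.

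For the SK model, Anari \emph{et al.}\ \cite{Ana24} obtained learning in total variation for small constant $\beta$, and Gaitonde and Mossel \cite{GM24} covered $\beta<1$. The closest work is that of Chandrasekaran and Klivans \cite{CK25}. They learn all of the couplings at a cost of $\exp(O(\beta^2+\beta\sqrt{\log p}))$ times a polynomial. Our regression step uses the same algorithm as theirs, namely that of \cite{KM17}.

The scarcity of small fields, known as the \emph{pseudogap}, was predicted in \cite{TAP77}. Palmer and Pond \cite{PP79} explained it heuristically: if many spins had small fields, reversing some of them together would improve the energy. See \cite{MW15} for a review and \cite{LMW12} for predictions on low-energy rearrangements. We follow the stability idea of \cite{PP79}. The difficulty in making it rigorous is that the set of spins with small fields depends on the couplings among them.

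\subsection{Contributions}

Table~\ref{tbl} compares our results with earlier work.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Criterion & This paper & Best previous \cite{CK25}\\
\hline\hline
Total variation, fixed accuracy and confidence & every $\beta$ & $\beta=O(\sqrt{\log p})$\\
\hline
Approximate recovery & if and only if $\beta=O(\log p)$ & $\beta=O(\sqrt{\log p})$, no converse\\
\hline
Exact recovery with probability $1-1/p$ & if and only if $\beta=O(\sqrt{\log p})$ & $\beta=O(\sqrt{\log p})$, no converse\\
\hline
\end{tabular}
\medskip
\caption{Values of $\beta\ge1$ for which polynomial time and samples suffice.}\label{tbl}
\end{table}

The table shows the following:
\begin{enumerate}
\item No temperature is too low for learning the distribution efficiently.
\item Approximate recovery is possible well beyond the threshold for exact recovery. This differs from the minimax setting of \cite{SC16}, where the two criteria have similar lower bounds.
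\item When $\beta\gg\log p$, the distribution is learnable although, with polynomially many samples, the signs of the couplings can be guessed essentially no better than by chance.
\end{enumerate}

Our analysis starts from the fact that the law of $J$ given one sample is strongly log-concave. It stays so when we also condition on which $k$ spins have the smallest fields. Halving $k$ repeatedly then shows that the couplings among these spins behave like fresh Gaussians, without the logarithmic loss of a union bound. This yields the pseudogap, and integration by parts turns the pseudogap into freezing. The Parisi formula is not used.

\section{Main Results}

We state the results here. Section~\ref{sec:aux} collects tools, Section~\ref{sec:frozen} analyzes the frozen spins, and Section~\ref{sec:app} deduces the theorems.

\subsection{Learning the Distribution}

\begin{thm}\label{thm:tv}
\emph{(Total variation)} Let $\epsilon,\delta\in(0,1)$ and $\kappa=\delta^{-1}\log(3/\epsilon)$. For every $\beta>0$, the algorithm of Section~\ref{sec:alg} uses at most
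\begin{equation}
p^{C}\exp\big(C\kappa^2\log(2\kappa)\big)
\end{equation}
samples and time. With probability at least $1-\delta$, it outputs an Ising model $\widetilde P$ with $d_{\rm TV}(\widetilde P,P_J)\le\epsilon$.
\end{thm}

The bound does not involve $\beta$, and the exponent of $p$ does not involve $\epsilon$ or $\delta$. In polynomial time one can even reach $\epsilon=\exp(-(\log p)^{0.49})$ with $\delta=o(1)$. For fixed $\delta$ and $\epsilon=p^{-O(1)}$, the cost is quasi-polynomial. As in \cite{CK25}, the output is a set of couplings, and we do not claim that it can be sampled efficiently.

\subsection{Recovering the Couplings}

\begin{thm}\label{thm:rec}
\emph{(Sample complexity of recovery)} For $p,\beta\ge C$ and $\delta\in(0,\frac14]$,
\begin{equation}
\exp\Big(c\beta\sqrt{\log(1/\delta)}\Big)\le n^*(\delta)\le (p/\delta)^{C}\exp\Big(C\beta\sqrt{\log(1/\delta)}\Big).
\end{equation}
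The upper bound holds for all $p\ge3$ and $\beta\ge1$, and also bounds the running time. The algorithm attaining it estimates each $J_{ij}$ to within $\delta/p$ with probability at least $1-\delta$.
\end{thm}

Exact recovery with probability $1-1/p$ implies $\EE[\err]\le p^{-1}$, and is implied by $\EE[\err]\le p^{-3}$. This gives the last row of Table~\ref{tbl}, so the range in \cite{CK25} is optimal at this confidence level. Fixing $\delta$ gives the middle row, where the next theorem covers error rates between $\frac14$ and $\frac12$.

\begin{thm}\label{thm:weak}
\emph{(No advantage over guessing)} Every learner with $n$ samples satisfies
\begin{equation}
\EE[\err]\ge\frac12-\frac{5\log(en)}{\beta}-\frac{2}{\sqrt p}.
\end{equation}
\end{thm}

\subsection{Freezing}

Theorem~\ref{thm:tv} rests on the following property of the SK measure.

\begin{thm}\label{thm:freeze}
\emph{(Only spins with small fields move)} Let $L\ge C\log p$, $\Lambda\ge1$ and $X\sim P_J$. With probability at least $1-C\Lambda\sqrt{(\log L)/L}$ over $(J,X)$, the following holds for a set of configurations $x$ of $P_J$-probability at least $1-2e^{-\Lambda}$. One of $x,-x$ differs from $X$ in fewer than $Lp/\beta^2$ spins, and each of these spins has $\beta|h_i(X)|\le18L$.
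\end{thm}

For $L$ of order $\log p$, every spin that moves can therefore be reversed on its own at only a polynomial cost in probability. The remaining spins act as one block.

\section{Auxiliary Results}\label{sec:aux}

\subsection{A Counting Bound for Approximate Recovery}

The version of Fano's inequality in \cite{SC16} compares the data with a reference model and counts the graphs near an estimate. We need a variant in which the correlated group, and hence the reference model, depends on the data.

\begin{lem}\label{lem:fano}
Let $F\subseteq[p]$ be a function of the samples such that the restrictions of all samples to $F$ agree up to a global sign. Then every learner has $\EE[\err]\ge\frac12-\EE|F^c|/p-2/\sqrt p$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:fano}.
\end{proof}

\subsection{Properties of the Couplings Given One Sample}

Let $X\sim P_J$. We apply the usual gauge transformation \cite{Nis01}, replacing $J_{ij}$ by $J_{ij}X_iX_j$ and any further sample $X'$ by $\sigma=(X_iX_i')_i$. Then $X$ becomes the all-ones vector $\one$. The Gaussian density $\gamma$ of $J$ is invariant under sign changes, so the transformed matrix has density
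\begin{equation}
\nu(J)=2^p\gamma(J)P_J(\one),
\end{equation}
and given this matrix, $\sigma\sim P_J$. \emph{In this subsection and in Section~\ref{sec:frozen}, $J$ has law $\nu$ unless stated otherwise.} We write $\av{\cdot}$ for the average over $\sigma\sim P_J$, and $\av{\cdot}_B$ for that average conditioned on $\sigma\in B$.

Put $h_i=h_i(\one)=\sum_jJ_{ij}$, $h(A)=\sum_{i\in A}h_i$ and $J(A)=\sum_{\{i,j\}\subseteq A}J_{ij}$. Direct calculation gives
\begin{equation}\label{eq:flip}
H(\one^A)-H(\one)=4J(A)-2h(A),\qquad h_i+h_i(\one^A)=2\sum_{j\in A}J_{ij}\quad(i\in A).
\end{equation}
Let $R=\frac1p\sum_j\sigma_j$. Let $\Delta=\{i:\sigma_i=-1\}$ if $R\ge0$, and $\Delta=\{i:\sigma_i=1\}$ otherwise. Then $\sigma=\pm\one^\Delta$ and $|R|=1-2|\Delta|/p$. Define
\begin{equation}
w_i(\sigma)=1-\sigma_iR=\begin{cases}1+|R|&i\in\Delta\\1-|R|&i\notin\Delta,\end{cases}
\qquad D_i=\frac1p\sum_{j\ne i}\frac{\partial}{\partial J_{ij}} .
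\end{equation}
We have $D_i(H(\one)-H(\sigma))=w_i(\sigma)$. Hence, for every fixed non-empty set $B$ of configurations,
\begin{equation}\label{eq:deriv}
D_i\log P_J(B)=\beta\big(\av{w_i}-\av{w_i}_B\big).
\end{equation}

\begin{lem}\label{lem:basic}
(i) Let $J$ have a density proportional to $\gamma$ times a log-concave function, and let $f$ be $\lambda$-Lipschitz in $(J_{ij})_{i<j}$ for the Euclidean norm. Then $\EE e^{s(f-\EE f)}\le e^{s^2\lambda^2/(2p)}$ for all real $s$. This applies to $\gamma$, to $\nu$, to $\nu$ conditioned on a convex set, and to the law of $J$ given $\sigma$.

(ii) For bounded Lipschitz $f$,
\begin{equation}\label{eq:ibp}
\EE[D_if]=\EE\big[(h_i-\beta\av{w_i})f\big].
\end{equation}

(iii) We have $0\le\beta\EE\av{w_i}=\EE h_i\le2$ and $\EE|h_i|\le3$. For $s\ge0$, $\PP[|h_i|>2+s]\le2e^{-s^2/2}$.

(iv) We have $\EE h_i^-=\EE[h_i^+e^{-2\beta h_i}]$. For $s\ge0$, $\PP[\beta h_i<-s]\le e^{-2s}$.
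\end{lem}
\begin{proof}
Part (i) is the concentration inequality for strongly log-concave measures \cite{BL00}. It applies in the listed cases because $\log P_J(x)$ is concave in $J$.

Part (ii) is integration by parts, since $D_i\log\gamma=-h_i$ and $D_i\log P_J(\one)=\beta\av{w_i}$. Identities of this type also underlie \cite{GG98}.

For (iii), take $f=1$ in (ii), and note that $p\,\EE h_i=2\EE H(\one)\le2\EE\max_xH(x)\le2p\sqrt{\log2}$. The last step holds because the maximum is gauge invariant, and under $\gamma$ it is a maximum of $2^p$ Gaussians of variance at most $p/2$. The other bounds follow from (i) with $\lambda=\sqrt p$.

For (iv), reversing spin $i$ of a sample negates its field and multiplies its probability by $e^{-2\beta h_i}$. Hence $\EE f(-h_i)=\EE[f(h_i)e^{-2\beta h_i}]$ for all $f\ge0$.
\end{proof}

\subsection{Regression at a Reference Sample}

The next lemma concerns an arbitrary Ising model $P(x)\propto\exp(\sum_{i<j}\theta_{ij}x_ix_j)$. It shows that a coupling can be learned when both of its endpoints have moderate fields in one fresh sample.

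\begin{lem}\label{lem:reg}
Let $a\ge\log p$, and suppose that $|\theta_{ij}|\le a$ for all pairs. With $e^{Ca}$ samples and time, one can compute a matrix $\hat\theta$ with zero diagonal, not necessarily symmetric, with the following property. Let $X$ be a fresh sample, $b=\theta X$ and $\hat b=\hat\theta X$. With probability at least $1-e^{-a}$, for all $i\ne j$:

(i) if $\min\{|b_i|,|\hat b_i|\}\le a$, then $|\hat b_i-b_i|\le e^{-a}$;

(ii) if $|b_i|,|b_j|\le a+1$, then $|\hat\theta_{ij}-\theta_{ij}|\le e^{-a}$.
\end{lem}
\begin{proof}
See Appendix~\ref{app:reg}.
\end{proof}

\section{Frozen Groups and Bounds on their Sizes}\label{sec:frozen}

The first two subsections produce the frozen groups used in the lower bounds. The other three lead to Theorem~\ref{thm:freeze}.

\subsection{A Typical Frozen Group}

\begin{lem}\label{lem:most}
Draw $n$ independent configurations from $P_J$. The probability that a given spin $i$ lies in $\Delta$ for at least one of them is at most $5\log(en)/\beta$.
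\end{lem}
\begin{proof}
Let $B=\{\sigma:i\in\Delta\}$ and $q=P_J(B)$. By \eqref{eq:deriv},
\[
-D_iq=\beta q(1-q)\big(\av{|R|}_B+\av{|R|}_{B^c}\big)\ge\beta q(1-q)\av{|R|}_{B^c}\ge\beta q\big(1-\av{w_i}\big).
\]
The last step holds because $1-w_i$ equals $|R|$ on $B^c$ and is non-positive on $B$. Let
\[
f=\int_q^1\frac{1-(1-y)^n}{y}\,dy,\qquad\text{so that}\qquad 0\le f\le\sum_{j=1}^n\frac1j\le\log(en).
\]
Then $D_if\ge\beta(1-(1-q)^n-\av{w_i})$, while \eqref{eq:ibp} gives $\EE[D_if]\le\log(en)\EE|h_i|$. Lemma~\ref{lem:basic}(iii) now yields $\EE[1-(1-q)^n]\le(3\log(en)+2)/\beta$.
\end{proof}

\subsection{A Rare, Deeply Frozen Pair}

\begin{lem}\label{lem:pair}
Let $\beta\ge16$ and $a\ge1$. With probability at least $\frac12e^{-25a^2}$, one of the two values of $\sigma_1\sigma_2$ has $P_J$-probability at most $e^{-\beta a}$. This holds under both $\nu$ and $\gamma$.
\end{lem}
\begin{proof}
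The event is gauge invariant, so we may work under $\nu$. Let $\mathcal A$ be the set of $J$ with $\av{w_1+w_2}\le1$ and $h_1+h_2\le24$. Markov's inequality and Lemma~\ref{lem:basic}(iii) give $\nu(\mathcal A)\ge\frac12$.

For $J\in\mathcal A$, let $J'_{ij}=J_{ij}+\frac ap|\{i,j\}\cap\{1,2\}|$. This translation increases $H(\one)-H(\sigma)$ by $a(w_1+w_2)\ge0$, so $P_{J'}(\one)\ge P_J(\one)$. Also $\gamma(J')/\gamma(J)=e^{-a(h_1+h_2)-a^2}\ge e^{-25a^2}$. The translate of $\mathcal A$ therefore has $\nu$-measure at least $\frac12e^{-25a^2}$. Finally, $w_1+w_2=2$ whenever $\sigma_1\ne\sigma_2$, so Jensen's inequality gives
\[
P_{J'}(\sigma_1\ne\sigma_2)\le\frac{e^{-2\beta a}}{\av{e^{-\beta a(w_1+w_2)}}}\le e^{-\beta a}.\qedhere
\]
\end{proof}

\subsection{Couplings Among the Spins with the Smallest Fields}

The fields are almost surely distinct. Let $h_{(1)}<\dots<h_{(p)}$ be their ordered values, and let $S_k$ be the set of spins carrying the first $k$. Put $M_k=\max_{A\subseteq S_k}J(A)$.

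\begin{lem}\label{lem:fresh}
(i) Let $1\le l\le K\le p$ be integers and $u\ge0$. With probability at least $1-e^{-u}$, every $A\subseteq S_K$ with $|A|\le l$ satisfies
\[
J(A)\le Cl\sqrt{\big(l\log(eK/l)+u\big)/p}.
\]
(ii) There is $c_1\in(0,1]$ such that $\PP[M_k<c_1k\sqrt{k/p}]\le e^{-c_1k}$ for $C\le k\le p$.
\end{lem}
\begin{proof}
We first prove a comparison with independent Gaussians. Let $r\ge2$, and let $f$ be a function of the couplings inside a set of $r$ spins that is invariant under relabeling and $1$-Lipschitz in each coupling. For $|S|\ge r$, let $U(S)$ be the average of $f$ over the $r$-subsets of $S$. Each pair belongs to a fraction $\binom r2/\binom{|S|}2$ of these subsets. Hence $U(S)$ has Euclidean Lipschitz constant at most $\binom r2\binom{|S|}2^{-1/2}\le r^2/|S|$. Let $\mu_k=\EE U(S_k)$, and let $\mu$ be the mean of $f$ under $\gamma$. We claim that
\begin{equation}\label{eq:fresh}
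|\mu_k-\mu|\le14r^2/\sqrt{kp}\qquad(r\le k\le p).
\end{equation}

Let $k<K\le\min\{2k,p\}$, and condition on $S_K=S$. This event is the convex set $\{h_i<h_j\text{ for all }i\in S,\,j\notin S\}$, so Lemma~\ref{lem:basic}(i) applies. The conditional law is invariant under permutations of $S$, and all choices of $S$ are equivalent. Hence $U(T)$ has conditional mean $\mu_K$ for every fixed $k$-subset $T\subseteq S$. The set $S_k$ is one of at most $4^k$ such subsets, so the sub-Gaussian maximal inequality gives
\[
|\mu_k-\mu_K|\le\frac{r^2}{k}\sqrt{\frac{2\log(2\cdot4^k)}{p}}\le\frac{3r^2}{\sqrt{kp}} .
\]
Likewise, a matrix with law $\nu$ is one of the $2^p$ gauge transforms of a matrix with law $\gamma$. Each fixed transform has law $\gamma$, so $|\mu_p-\mu|\le3r^2/p$. Summing along $k,2k,4k,\dots,p$ proves \eqref{eq:fresh}.

For (i), take $r=2$ and let $f$ be the single coupling. Given $S_K$, each coupling inside $S_K$ has mean at most $56/\sqrt{Kp}$. Thus $J(A)$ has conditional mean at most $28l\sqrt{l/p}$, and it is $l$-Lipschitz. Apply Lemma~\ref{lem:basic}(i) and a union bound over the at most $(eK/l)^l$ sets $A$.

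For (ii), let $f$ be the maximum of $J(A)$ over the subsets $A$ of the $r$ spins. To bound $\mu$, split the spins into parts $T_1,T_2$ of sizes $\lfloor r/2\rfloor,\lceil r/2\rceil$, and take $A=T_1\cup\{j\in T_2:\sum_{i\in T_1}J_{ij}>0\}$. The couplings within each part contribute zero on average, so
\[
\mu\ge|T_2|\sqrt{|T_1|/(2\pi p)}\ge r^{3/2}/(9\sqrt p).
\]
With $r=\lfloor10^{-5}k\rfloor$, \eqref{eq:fresh} gives $\EE M_k\ge\mu_k\ge r^{3/2}/(18\sqrt p)\ge ck\sqrt{k/p}$. Given $S_k$, the variable $M_k$ is $k$-Lipschitz, and by symmetry its mean is still $\EE M_k$. Lemma~\ref{lem:basic}(i) completes the proof.
\end{proof}

\subsection{The Pseudogap}

\begin{lem}\label{lem:gap}
There are $c_0,C_0$ such that, for all integers $k$ with $C_0(1+p/\beta^2)\le k\le p$,
\begin{equation}\label{eq:gap}
\PP\big[h_{(k)}\le c_0\sqrt{k/p}\big]\le e^{-c_0k}.
\end{equation}
Consequently, for all $t\ge0$,
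\begin{equation}\label{eq:cdf}
\PP[h_i\le t]\le C\big(t^2+\beta^{-2}+p^{-1}\big).
\end{equation}
\end{lem}
\begin{proof}
Set $c_0=c_1/2$. We prove \eqref{eq:gap} by downward induction on $k$, assuming it for all $j$ with $k<j\le p$. For $k=p$ this assumption is empty. Put $\tau=\sqrt{k/p}$, so that $\beta\tau\ge\sqrt{C_0}$. The constants $C_1,C_2,C_3$ below do not depend on $C_0$.

By Lemma~\ref{lem:fresh}, with $l=K=u=k$ in part (i), we have $c_1k\tau\le M_k\le C_1k\tau$ except with probability $2e^{-c_1k}$. Let $\mathcal E$ be the event that these bounds hold and $h_{(k)}\le c_0\tau$.

On $\mathcal E$, choose $A\subseteq S_k$ to maximize the gain $\Gamma=H(\one^A)-H(\one)$. By \eqref{eq:flip}, $\Gamma\ge4M_k-2c_0k\tau\ge c_1k\tau$. Maximality implies $h_i(\one^A)\ge0$ for $i\in A$, since otherwise removing $i$ would increase the gain. By \eqref{eq:flip} again,
\[
\sum_{i\in A}h_i(\one^A)=\Gamma/2+2J(A)\le C_2\Gamma,\qquad C_2=\tfrac12+2C_1/c_1 .
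\]
If $\sqrt{C_0}\ge2C_2$, it follows that
\begin{equation}\label{eq:gain}
\beta\Gamma\ge\tfrac12c_1\beta k\tau+\frac1\tau\sum_{i\in A}h_i(\one^A)^+ .
\end{equation}

Now undo the gauge transformation and fix the original matrix $J$. To each sample $x$ for which $\mathcal E$ occurs, we have assigned a set $A$ with $|A|\le k$ and a configuration $y=x^A$ with $P_J(x)=e^{-\beta\Gamma}P_J(y)$. The pair $(y,A)$ determines $x$. Summing over all such pairs, using \eqref{eq:gain}, and averaging over $J$, we obtain
\begin{equation}\label{eq:inj}
\PP[\mathcal E]\le e^{-c_1\beta k\tau/2}\,\EE\sum_{|A|\le k}\prod_{i\in A}e^{-h_i^+/\tau}\le e^{-c_1\beta k\tau/2}\,s^{-k}\,\EE e^{sQ}.
\end{equation}
Here $s=c_0/2\le1$ and $Q=\sum_ie^{-h_i^+/\tau}$, and we used $\sum_{|A|\le k}\prod_{i\in A}a_i\le s^{-k}\prod_i(1+sa_i)$ for $a_i\ge0$.

Let $j^*$ be the largest $j>k$ with $h_{(j)}\le c_0\sqrt{j/p}$, or $j^*=k$ if there is none. Then
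\[
Q\le j^*+\sum_{j\ge1}e^{-c_0\sqrt{j/k}}\le j^*+2k/c_0^2 .
\]
The induction hypothesis gives $\EE e^{sj^*}\le e^{sk}+\sum_{j\ge1}e^{-sj}$, so $s^{-k}\EE e^{sQ}\le e^{C_3k}$. For $C_0$ large, \eqref{eq:inj} gives $\PP[\mathcal E]\le e^{-c_1k}$, and $3e^{-c_1k}\le e^{-c_0k}$. This proves \eqref{eq:gap}.

For \eqref{eq:cdf}, write $p\,\PP[h_i\le t]=\sum_k\PP[h_{(k)}\le t]$. Bound the terms with $k\le C_0(1+p/\beta^2)+pt^2/c_0^2$ by one, and the others by \eqref{eq:gap}.
\end{proof}

\subsection{The Distance Between Two Samples}

We first show that nearby samples can disagree only where the fields are small.

\begin{lem}\label{lem:near}
Let $u\ge\log p$. The probability, over $J$ and $\sigma$, that $|\Delta|\le up/\beta^2$ and some $i\in\Delta$ has $\beta|h_i|>18u$ is at most $e^{-u}$.
\end{lem}
\begin{proof}
Condition on a value of $\sigma$ with $|\Delta|\le up/\beta^2$. The density of $J$ is then proportional to $\gamma(J)P_J(\one)P_J(\sigma)$. Each partial derivative of $\log P_J(x)$ is at most $2\beta$ in absolute value, so integration by parts gives $|\EE[J_{ij}\mid\sigma]|\le4\beta/p$. For $i\in\Delta$, the variable $Y_i=\beta\sum_{j\in\Delta}J_{ij}$ thus has conditional mean at most $4u$. It is $\sqrt{up}$-Lipschitz, so $\PP[Y_i>8u\mid\sigma]\le e^{-8u}$.

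Without the conditioning, $h_i$ and $h_i(\sigma)$ have the same law. By Lemma~\ref{lem:basic}(iv), each is below $-2u/\beta$ with probability at most $e^{-4u}$. By \eqref{eq:flip}, $\beta h_i=2Y_i-\beta h_i(\sigma)$ for $i\in\Delta$. Hence $-2u\le\beta h_i\le18u$ on $\Delta$ outside events of total probability at most $3pe^{-4u}\le e^{-u}$.
\end{proof}

It remains to show that distant samples are rare.

\begin{lem}\label{lem:shell}
Let $z\ge C\log p$, $k=zp/\beta^2$, $\eta=\sqrt{(\log z)/z}$ and $B=\{\sigma:k\le|\Delta|<2k\}$. For every $\Lambda\ge1$,
\[
\PP\big[P_J(B)>e^{-\Lambda}\big]\le C\Lambda\eta .
\]
\end{lem}
\begin{proof}
We may assume that $B$ is non-empty, so that $\frac12<k\le p/2$. For a large constant $C_4$, put
\[
t=C_4\sqrt{z\log z}/\beta=C_4\sqrt{(k\log z)/p}.
\]
Let $\phi$ equal $1$ on $(-\infty,t]$ and $0$ on $[2t,\infty)$, and be linear in between. Define $W(\sigma)=\sum_i\phi(h_i)w_i(\sigma)$. Since $w_i\ge1$ on $\Delta$ and $\sum_iw_i=p(1-R^2)$,
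\begin{equation}\label{eq:W}
|\{i\in\Delta:h_i\le t\}|\le W\le4|\Delta| .
\end{equation}

\emph{Step 1: $W$ is large on almost all of $B$.} We claim that, except with probability $C\eta$ over $J$,
\begin{equation}\label{eq:regular}
P_J\big(B\cap\{W<k/2\}\big)\le e^{-2\sqrt z}.
\end{equation}
Let $l=\lfloor2k\rfloor\ge k$ and $K=\min\{p,\lceil C_5zk\rceil\}$, where $C_5$ is a large constant chosen before $C_4$. We have the following:
\begin{itemize}
\item Apply Lemma~\ref{lem:near} with $u=2z$, and then Markov's inequality. Except with probability $e^{-z}$, all of $B$ apart from $P_J$-mass $e^{-z}$ satisfies $\beta h_i\le36z$ for every $i\in\Delta$.
\item If $K<p$, then \eqref{eq:gap} gives $\beta h_{(K)}>c_0\sqrt{C_5}\,z\ge36z$ except with probability $e^{-z}$. The configurations just described then have $\Delta\subseteq S_K$. This inclusion is trivial if $K=p$.
\item We have $K/l\le2C_5z$. By Lemma~\ref{lem:fresh}(i) with $u=\log z$, except with probability $1/z$, every $\sigma\in B$ with $\Delta\subseteq S_K$ has $J(\Delta)\le Ck\sqrt{(k\log z)/p}\le kt/16$.
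\item At most $2(eK/l)^l\le e^{Ck\log z}$ configurations in $B$ have $\Delta\subseteq S_K$. Those among them with $H(\one)-H(\sigma)>kt/8$ have total mass at most $e^{Ck\log z-\beta kt/8}\le e^{-3\sqrt z}$. For the others, \eqref{eq:flip} gives $h(\Delta)\le2J(\Delta)+kt/16\le kt/4$.
\item By Lemma~\ref{lem:basic}(iv) and \eqref{eq:cdf},
\[
\EE h_i^-\le\frac1\beta\EE e^{-\beta h_i^+}=\int_0^\infty e^{-\beta s}\,\PP[h_i\le s]\,ds\le\frac C\beta\Big(\frac1{\beta^2}+\frac1p\Big)\le\frac{Ck}{\beta p}.
\]
Hence $\sum_ih_i^-\le kt/4$ except with probability $C/(\beta t)\le C\eta$.
\end{itemize}
Outside the exceptional events, all of $B$ apart from mass $e^{-z}+e^{-3\sqrt z}\le e^{-2\sqrt z}$ has $\sum_{i\in\Delta}h_i^+\le kt/2$. At most $k/2$ spins of such a $\Delta$ have $h_i>t$, so $W\ge k/2$ by \eqref{eq:W}. This proves \eqref{eq:regular}.

\emph{Step 2: A bound in expectation.} Let $V=\sum_i\phi(h_i)D_i$, and let $\psi$ be a Lipschitz function of $J$ with $0\le\psi\le\Lambda$. Apply \eqref{eq:ibp} to $\phi(h_i)\psi$ and sum over $i$:
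\begin{align}
\EE[V\psi]+\beta\EE[\av W\psi]&=\sum_i\EE\Big[\Big(h_i\phi(h_i)-\tfrac{p-1}p\phi'(h_i)\Big)\psi\Big]\nonumber\\
&\le\Lambda p\,(2t+1/t)\,\PP[h_1\le2t]\le C\Lambda pt\le C\Lambda\beta k\eta.\label{eq:master}
\end{align}
Here we used $\PP[h_1\le2t]\le\min\{1,Ct^2\}$, which follows from \eqref{eq:cdf} since $t\ge\max\{1/\beta,1/\sqrt p\}$.

Taking $\psi=1$, with $1$ in place of $\Lambda$, gives $\EE\av W\le Ck\eta$. Together with \eqref{eq:regular}, this yields $\EE P_J(B)\le C\eta$. Summing this bound over $z,2z,4z,\dots$, where empty sets contribute nothing, we obtain
\begin{equation}\label{eq:mean}
\EE P_J\big(|\Delta|\ge zp/\beta^2\big)\le C\sqrt{(\log z)/z}\qquad\text{for all }z\ge C\log p .
\end{equation}

\emph{Step 3: An exponential bound.} We may assume $\Lambda\le\sqrt z$, since otherwise the lemma is trivial. Let
\[
B_0=\{\sigma:|\Delta|<k/32\},\qquad\ell=\log\frac{P_J(B_0)}{P_J(B)},\qquad\psi=\min\{\ell^+,\Lambda\}.
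\]
Almost everywhere, $V\psi$ equals $V\ell$ if $0<\ell<\Lambda$ and vanishes otherwise. By \eqref{eq:deriv} and \eqref{eq:W},
\[
V\ell=\beta\big(\av W_B-\av W_{B_0}\big)\ge\beta\big(\av W_B-k/8\big).
\]
In particular, $V\psi\ge-\beta k/8$.

Let $\mathcal G$ be the event that \eqref{eq:regular} holds and $P_J(B_0)>\frac12$. After enlarging the constant in the hypothesis on $z$, we may apply \eqref{eq:mean} at $z/32$, and so $\PP[\mathcal G^c]\le C\eta$. On $\mathcal G$ we have $\ell>0$. If also $\ell<\Lambda$, then $P_J(B)\ge\frac12e^{-\sqrt z}\ge2e^{-2\sqrt z}$. In that case \eqref{eq:regular} gives $\av W_B\ge k/4$, so $V\psi\ge\beta k/8$. Dropping the non-negative term $\beta\EE[\av W\psi]$ from \eqref{eq:master}, we find
\[
\frac{\beta k}8\big(\PP[\mathcal G\cap\{\ell<\Lambda\}]-\PP[\mathcal G^c]\big)\le\EE[V\psi]\le C\Lambda\beta k\eta .
\]
Thus $\PP[\ell<\Lambda]\le C\Lambda\eta$. Since $P_J(B)>e^{-\Lambda}$ implies $\ell<\Lambda$, the lemma follows.
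\end{proof}

\section{Applications to Learning}\label{sec:app}

\subsection{Proof of Theorem~\ref{thm:freeze}: Freezing}

We may assume $\Lambda\le\sqrt L$. For $r=0,1,\dots$, apply Lemma~\ref{lem:shell} with $z=2^rL$ and with $\Lambda+r+1$ in place of $\Lambda$. The exceptional probabilities sum to at most $C\Lambda\sqrt{(\log L)/L}$. Outside these events, $P_J(|\Delta|\ge Lp/\beta^2)\le e^{-\Lambda}$.

Next apply Lemma~\ref{lem:near} with $u=L$, and Markov's inequality. Except with probability $e^{-L/2}$, the configurations with $|\Delta|<Lp/\beta^2$ and $\beta|h_i|>18L$ for some $i\in\Delta$ have mass at most $e^{-L/2}\le e^{-\Lambda}$. Undoing the gauge transformation proves the theorem. From now on, $J$ again has its original law $\gamma$.

\subsection{Proof of Theorem~\ref{thm:tv}: Total Variation}\label{sec:alg}

Let $\theta=\beta J$, $\Lambda=\log(3/\epsilon)$, $L=C_6(\log p+\kappa^2\log(2\kappa))$ and $a=19L$. For $C_6$ large, the exceptional probability in Theorem~\ref{thm:freeze} is at most $\delta/2$, and $e^{-L}\le\min\{\delta/4,\epsilon/3\}$.

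\medskip
\noindent\fbox{\parbox{0.96\columnwidth}{
\textbf{Algorithm [Regression with a frozen clique]:}
\begin{itemize}
\item Draw a reference sample $X$.
\item If $\beta^2\ge pL$, set $S=\emptyset$. Otherwise, compute $\hat\theta$ from further samples as in Lemma~\ref{lem:reg}, and set $S=\{i:|(\hat\theta X)_i|\le a\}$. Let $F=[p]\setminus S$.
\item Give each pair $\{i,j\}$ with $i\in S$ the coupling $\hat\theta_{ij}$, taking $i<j$ if both lie in $S$. Let $\Omega$ be the sum of the absolute values of these couplings.
\item Give each pair $\{i,j\}\subseteq F$ the coupling $(\Omega+p+a)X_iX_j$. Output the resulting model $\widetilde P$.
\end{itemize}}}
\medskip

The cost is $e^{CL}$, as required. If $\beta^2<pL$, then each $\theta_{ij}$ has variance below $L$, so $\max|\theta_{ij}|\le a$ except with probability $e^{-L}$. Hence, with probability at least $1-\delta$, the conclusion of Theorem~\ref{thm:freeze} holds, and so does that of Lemma~\ref{lem:reg} when it is used. We work on this event. With $T=\{x:x_F=\pm X_F\}$, we have the following:
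\begin{itemize}
\item $P_J(T^c)\le2e^{-\Lambda}$. If $\beta^2\ge pL$, then Theorem~\ref{thm:freeze} gives mass at least $1-2e^{-\Lambda}$ to $\{X,-X\}$. Otherwise, Lemma~\ref{lem:reg}(i) places every spin with $\beta|h_i(X)|=|b_i|\le18L$ in $S$, and Theorem~\ref{thm:freeze} again gives the bound.
\item $\widetilde P(T^c)\le e^{-a}$. Any $x\notin T$ has $x_ix_j\ne X_iX_j$ for some pair in $F$, so $\widetilde P(x)\le e^{-2(p+a)}\widetilde P(X)$. There are at most $2^p$ such $x$.
\item The two models are within total variation $4p^2e^{-a}$ when conditioned on $T$. To see this, let $E=\hat\theta-\theta$. For $i,j\in S$, Lemma~\ref{lem:reg} gives $|(EX)_i|\le e^{-a}$ and $|b_i|\le a+1$, and hence $|E_{ij}|\le e^{-a}$. It follows that $|\sum_{j\in F}E_{ij}X_j|\le pe^{-a}$ for $i\in S$. On $T$, the terms inside $F$ are constant, so up to an additive constant,
\[
\log\frac{\widetilde P(x)}{P_J(x)}=\sum_{i<j,\ i,j\in S}E_{ij}x_ix_j\pm\sum_{i\in S}x_i\sum_{j\in F}E_{ij}X_j .
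\]
The right-hand side is at most $2p^2e^{-a}$ in absolute value, which gives the claim.
\end{itemize}
Adding the three bounds gives $d_{\rm TV}(\widetilde P,P_J)\le2e^{-\Lambda}+5p^2e^{-a}\le\epsilon$.

\subsection{Proofs of Theorems~\ref{thm:rec}--\ref{thm:weak}: Recovery of the Couplings}

For Theorem~\ref{thm:weak}, take the first sample as the reference. Let $F$ consist of the spins that lie in $\Delta$ for none of the other samples. All samples agree on $F$ up to sign, and Lemma~\ref{lem:most} gives $\EE|F^c|/p\le5\log(en)/\beta$. Now apply Lemma~\ref{lem:fano}.

For the upper bound in Theorem~\ref{thm:rec}, let $s=\sqrt{2\log(10/\delta)}$. Apply Lemma~\ref{lem:reg} to $\theta=\beta J$ with $a=\log(4p/\delta)+\beta(2+s)$, and output $\hat\theta_{ij}/\beta$ and its sign. The cost $e^{Ca}$ is as stated. For a fixed pair, we exclude the following events:
\begin{itemize}
\item Some coupling exceeds $2+s$ in absolute value. This has probability at most $p^2e^{-p(2+s)^2/2}\le\delta/10$.
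\item One of $|h_i(X)|,|h_j(X)|$ exceeds $2+s$. This has probability at most $4\delta/10$ by Lemma~\ref{lem:basic}(iii).
\item The conclusion of Lemma~\ref{lem:reg} fails although its hypothesis holds. This has probability at most $e^{-a}\le\delta/4$.
\item $|\theta_{ij}|\le e^{-a}$. Since $\beta\ge1$, this has probability at most $\sqrt p\,e^{-a}\le\delta/4$.
\end{itemize}
Outside these events, $|\hat\theta_{ij}-\theta_{ij}|\le e^{-a}\le\delta/p$ and the sign is correct.

For the lower bound, let $a=\max\{1,4\log(4n)/\beta\}$ and $\rho=\frac12e^{-25a^2}$. The log-odds of $x_1x_2=1$ under $P_J$ equal $2\beta J_{12}+\ell_0$, where $\ell_0$ depends only on the other couplings. By Lemma~\ref{lem:pair}, their absolute value is at least $\beta a-1$ with probability at least $\rho$. For large $p$, we have $\PP[|J_{12}|>a/8]\le2e^{-pa^2/128}\le\rho/2$. Hence $\PP[|\ell_0|\ge\beta a/2]\ge\rho/2$. By independence, the event
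\[
\{|\ell_0|\ge\beta a/2\}\cap\{|J_{12}|\le a/8\}
\]
has probability at least $\rho/4$.

Condition on this event, on $|J_{12}|$ and on the other couplings. The sign of $J_{12}$ is still uniform. For either sign, all $n$ samples have $x_1x_2=\sgn\ell_0$ except with probability $ne^{-\beta a/4}\le\frac14$. Given that they do, their law does not involve $J_{12}$. Any learner therefore errs on this pair with conditional probability at least $\frac14$. The same holds for every pair, so
\[
\EE[\err]\ge\rho/16\ge e^{-29a^2}.
\]
Suppose that $\EE[\err]\le\delta$. If $\delta<e^{-29}$, then $a>1$, and so $\log(4n)\ge\frac{\beta}{22}\sqrt{\log(1/\delta)}$. If $e^{-29}\le\delta\le\frac14$, then Theorem~\ref{thm:weak} gives $\log(en)\ge\beta/40$ for $p\ge256$. For $\beta\ge C$, each case implies the stated bound.

\section{Conclusion}

We have shown that the SK model can be learned in total variation, to any fixed accuracy and confidence, in polynomial time at every temperature. Its couplings can be recovered approximately up to $\beta$ of order $\log p$, and exactly with probability $1-1/p$ up to $\beta$ of order $\sqrt{\log p}$. Neither range can be extended with polynomially many samples. All three results come from frozen groups of spins, whose internal couplings cannot be seen and need not be known.

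Two questions are not settled here. The cost in Theorem~\ref{thm:tv} is quasi-polynomial in $1/\epsilon$ and exponential in a power of $1/\delta$, and we do not know whether it can be made fully polynomial. For exact recovery with a \emph{constant} failure probability, our results only place the threshold between $\sqrt{\log p}$ and $\log p$. It would also be natural to treat external fields and higher-order interactions.

\appendices

\section{Proof of Lemma~\ref{lem:fano}}\label{app:fano}

Let $m=\binom p2$. For $A\subseteq[p]$, let $Y_A=\sum_{\{i,j\}\subseteq A}\hat s_{ij}\sgn J_{ij}$. Fix $A$ and $v\in\{-1,1\}^A$, and let $T=\{x:x_A=\pm v\}$. Define a reference law $\mathbb Q_{A,v}$ under which $J\sim\gamma$ and the samples are drawn from $P_J(\cdot\mid T)$.

The terms of $H$ inside $A$ are constant on $T$, so $P_J(\cdot\mid T)$ does not depend on the couplings inside $A$. Under $\mathbb Q_{A,v}$, their signs are therefore independent, uniform, and independent of the learner's output. Hence $\EE_{\mathbb Q_{A,v}}e^{sY_A}\le e^{s^2m/2}$.

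In the true experiment, there is always a pair $(A,v)$ for which $F=A$ and all samples lie in $T$. There are $3^p$ pairs, and $P_J(x)\le P_J(x\mid T)$ for $x\in T$. Thus $\EE e^{sY_F}\le3^pe^{s^2m/2}$. Jensen's inequality, optimized over $s>0$, gives $\EE Y_F\le\sqrt{2mp\log3}$. At most $(p-1)|F^c|$ pairs are not contained in $F$, so $m(1-2\,\err)\le Y_F+(p-1)|F^c|$. Taking expectations,
\[
\EE[\err]\ge\frac12-\frac{\EE|F^c|}{p}-\sqrt{\frac{\log3}{p-1}},
\]
which implies the lemma.

\section{Proof of Lemma~\ref{lem:reg}}\label{app:reg}

Let $r_i(x)=(\tanh(\hat\theta x)_i-\tanh(\theta x)_i)^2$. Since $\EE[X_i\mid X_{-i}]=\tanh(\theta X)_i$, we may apply the Sparsitron guarantee \cite[Thm.~3.1]{KM17} to each spin. It gives the following. If each row of $\theta$ has $\ell_1$-norm at most $\omega$, where $\omega\ge1$, then $O(\omega^2\xi^{-2}\log(p/\xi))$ samples and time polynomial in $p,\omega,1/\xi$ suffice to find $\hat\theta$ such that, with probability at least $1-\xi$, $\EE r_i(X)\le\xi$ for all $i$. We take $\omega=pa$ and $\xi=e^{-54a}$, and condition on success.

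Let $X^j$ be $X$ with spin $j$ reversed. Since $P(X^j)/P(X)=e^{-2X_jb_j}$, we have $\EE[r_i(X^j)e^{-2X_jb_j}]=\EE r_i(X)\le\xi$. By Markov's inequality, except with probability $p^2\sqrt\xi$,
\[
r_i(X)\le e^{-27a}\quad\text{and}\quad r_i(X^j)\le e^{-27a+2|b_j|}\qquad\text{for all }i\ne j .
\]
The total failure probability is at most $\xi+p^2\sqrt\xi\le e^{-a}$.

The derivative of $\tanh$ is at least $e^{-10a}$ on $[-5a,5a]$. Hence $|y|\le4a$ and $(\tanh y-\tanh y')^2<e^{-22a}$ together imply $|y-y'|\le e^{-a}$. This proves (i). Under the hypothesis of (ii), both $|(\theta X)_i|$ and $|(\theta X^j)_i|$ are at most $3a+1\le4a$, and both $r_i(X)$ and $r_i(X^j)$ are at most $e^{-23a}$. So $((\hat\theta-\theta)X)_i$ and $((\hat\theta-\theta)X^j)_i$ are each at most $e^{-a}$ in absolute value. Their difference is $2X_j(\hat\theta_{ij}-\theta_{ij})$, which proves (ii).

\end{document}
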